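# A polynomial Margulis lemma and a polynomial height gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Margulis constant of closed hyperbolic $n$-manifolds is at least $n^{-C}$, with $C$ absolute. The known lower bounds were exponentially small. Consequently every hyperbolic $n$-manifold of finite volume contains an embedded ball of radius $n^{-C}$. We also prove a polynomial Margulis lemma for neat discrete subgroups of $\mathrm{GL}_d(\mathbb R)$. Both results follow from versions of Breuillard's height gap theorem and of uniform non-amenability for linear groups, with constants polynomial in the dimension, under a hypothesis on a single generator.

## 1. Introduction

Throughout, $c$, $C$ and the constants in $O(\cdot)$ are positive and absolute, and $n,d\ge2$. Generating sets are finite, symmetric and contain $1$.

### Previous results

Gendulphe [Ge] proved that every noncompact hyperbolic manifold of finite volume, in any dimension, contains an embedded ball of radius $\operatorname{arccosh}(\sqrt5/2)$. His proof uses a cusp. For closed $n$-manifolds the known radii decay exponentially: $4^{-(n+3)}$ by Buser and Karcher [BK], and $1/((n+3)\pi^{n-1})$ in the orientable case by Kellerhals [Ke]. Gorodski, Lange, Lytchak and Mendes [GLLM] record that even a dimension-free lower bound for the diameter seems to be open.

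The underlying problem is the size of the Margulis constant. For a discrete group $\Gamma<\operatorname{Isom}(\mathbb H^n)$ put
$$\Gamma_\varepsilon(x)=\langle\gamma\in\Gamma:\operatorname{dist}(x,\gamma x)\le\varepsilon\rangle .$$
The Margulis lemma says that this group is elementary, that is, virtually abelian, when $\varepsilon$ is small in terms of $n$. It is known that one may take $\varepsilon=e^{-O(n)}$ for manifolds [Ke], and $\varepsilon=e^{-O(n^2)}$ in general [BGS]. Kapovich constructed convex cocompact free groups for which one needs $\varepsilon=O(n^{-1/2})$; see [Be, §5]. In the same place Belolipetsky poses the problem of improving the lower bounds and suggests that a polynomial one should exist.

There is a parallel problem for linear groups. After work of Eskin, Mozes and Oh [EMO] and of Breuillard and Gelander [BG], Breuillard [Br1, Br2] proved that generating sets of non-virtually-solvable subgroups of $\mathrm{GL}_d(\overline{\mathbb Q})$ have normalized height, growth rate and non-amenability constant bounded below in terms of $d$ alone. These constants must tend to zero with $d$; see [Br2, §1] and also [SS]. Breuillard asked whether the height gap is polynomial in $d$. The question is recorded in the last section of Chen, Hurtado and Lee [CHL], whose proof of the height gap uses almost laws with a doubly exponential bound on their length.

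### New results

**Theorem A.** *Let $\Gamma<\operatorname{Isom}(\mathbb H^n)$ be discrete, let $x\in\mathbb H^n$ and let $\varepsilon\le n^{-C}$. Suppose that some loxodromic element of $\Gamma$, or some nontrivial unipotent element, moves $x$ by at most $\varepsilon$. Then $\Gamma_\varepsilon(x)$ is elementary.*

*In particular, $n^{-C}$ is a Margulis constant for all closed hyperbolic $n$-manifolds, and for all hyperbolic $n$-manifolds whose parabolic elements are unipotent.*

The last class includes finite-volume manifolds with torus cusps. It also includes Kapovich's examples, so the theorem is optimal up to the value of $C$.

**Corollary B.** *Every hyperbolic $n$-manifold of finite volume contains an embedded ball of radius $n^{-C}$. Every closed one has diameter at least $n^{-C}$ and volume at least $n^{-Cn}$.*

In even dimensions the last sentence already follows from Gauss–Bonnet. In odd dimensions the radii quoted above give only $e^{-O(n^2)}$ for the volume.

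A linear group is *neat* if the eigenvalues of each of its elements generate a torsion-free subgroup of $\mathbb C^*$. Every finitely generated subgroup of $\mathrm{GL}_d(\mathbb C)$ has a neat subgroup of finite index. The next theorem is a Margulis lemma in arbitrary rank.

**Theorem C.** *Let $\Gamma<\mathrm{GL}_d(\mathbb R)$ be discrete and neat, and let $\varepsilon\le d^{-C}$. For any Euclidean norm on $\mathbb R^d$, the elements $\gamma\in\Gamma$ with $\|\gamma\|,\|\gamma^{-1}\|\le e^\varepsilon$ generate a nilpotent group.*

Now let $\Gamma<\mathrm{GL}_d(\mathbb C)$ have Zariski closure $G$, and let $\mathfrak s$ be the quotient of $\operatorname{Lie}(G)$ by its solvable radical. Call $a\in\Gamma$ *active* if its adjoint action on $\mathfrak s$ either has an eigenvalue that is not a root of unity, or is unipotent and nontrivial. The normalized height $\hat h$ is recalled in §2.

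**Theorem D.** *Let $S$ be a generating set of $\Gamma<\mathrm{GL}_d(\mathbb C)$ that contains an active element.*

1. *If the entries of $S$ are algebraic, then $\hat h(S)\ge d^{-C}$.*
2. *For every finite $A\subset\Gamma$ we have $|SA|\ge(1+d^{-C})|A|$. In particular $|S^k|\ge(1+d^{-C})^k$ for all $k$.*

The hypothesis holds in the following two cases.

* **(a)** $G^\circ$ is semisimple, and some $a\in S$ has an eigenvalue on $\mathbb C^d$ that is not a root of unity, or is unipotent and nontrivial. Indeed, the adjoint representation has finite kernel and respects Jordan decompositions.
* **(b)** $\Gamma$ is neat and not virtually solvable. Then some generator acts nontrivially on $\mathfrak s$. Its eigenvalues there are ratios of its eigenvalues on $\mathbb C^d$, so the only possible root of unity among them is $1$.

Thus Theorem D answers Breuillard's question for all neat groups.

**What is not proved.** Theorem A says nothing when all nontrivial short elements are elliptic or non-unipotent parabolic. Likewise, Breuillard's question remains open when no word of polynomial length is active. We do not obtain a dimension-free radius for closed manifolds. Our exponents are large, and we have not optimized them.

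### Method

Suppose that $\hat h(S)$ is very small. Let $P$ be the spectral projection of a generator that separates roots of unity from its other eigenvalues. Equidistribution shows that $P$ is almost integral, and almost an orthogonal projection at most archimedean places. The commutator of two orthogonal projections has norm at most $1/2$, *in every dimension*. The product formula then forces $P$ to commute with its conjugates, which is impossible.

The use of equidistribution and the selection of a place by the product formula come from [Br1, Br2]. Playing smallness on the unitary group against the product formula is the strategy of [CHL]; here projections replace almost laws. To pass from height to non-amenability we use a wandering set, in the spirit of Furstenberg's lemma on invariant measures. This avoids proximal elements and exterior powers, which would cost exponential factors.

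## 2. Heights

Let $K$ be a number field, which we enlarge whenever convenient. Normalize each place $v$ to extend a standard absolute value of $\mathbb Q$, and give it mass $[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Write $\int$ for the weighted sum over all places. Write $\int_\infty$ for the weighted sum over archimedean places, which have total mass $1$. Put $e_v=1$ if $v$ is archimedean and $e_v=0$ otherwise. Let $\mathbb C_v$ be a completed algebraic closure of $K_v$.

For $\alpha\in K^*$ the product formula reads $\int\log|\alpha|_v=0$. The Weil height is $h(\alpha)=\int\log^+|\alpha|_v=h(1/\alpha)$. We use the following weak form of Dobrowolski's theorem [Do]: if $\alpha\ne0$ has degree $D$ and is not a root of unity, then
$$h(\alpha)\ge cD^{-2}.\tag{1}$$

For a generating set $S\subset\mathrm{GL}_d(K)$ put
$$r_v=\lim_{k\to\infty}\frac1k\log\max_{w\in S^k}\|w\|,\qquad \hat h(S)=\int r_v .$$
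The limit does not depend on the norm on $\mathbb C_v^d$. It is nonnegative, and zero for almost all $v$. Clearly $\hat h(S^k)=k\hat h(S)$. By submultiplicativity, every operator norm satisfies
$$\max_{w\in S^k}\|w\|\ge e^{kr_v}.\tag{2}$$
For $t>r_v$, the formula
$$\|x\|_t=\sup_{k\ge0}e^{-kt}\max_{w\in S^k}\|wx\|_{\sup}$$
defines a norm, ultrametric if $v$ is finite, with $\|s\|_t\le e^t$ for all $s\in S$.

The *length* of an integer linear combination is the sum of the absolute values of its coefficients.

**Lemma 1.** *Let $Z$ be an integer linear combination, of length at most $\ell$, of products of at most $k$ factors. Suppose that each factor is an element of $S$ or an eigenvalue of an element of $S$. Then every eigenvalue $z$ of $Z$ satisfies $\log|z|_v\le kr_v+e_v\log\ell$.*

*Proof.* We have $\|Z\|_t\le\ell^{e_v}e^{kt}$. Let $t$ decrease to $r_v$. ∎

The next lemma is a circumcentre argument of Breuillard and Breuillard–Fujiwara [Br1, BF].

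**Lemma 2.** *If $v$ is archimedean and $r_v\le1/k$ for an integer $k\ge1$, then some Hermitian norm satisfies $\log\|s\|\le4d/\sqrt k$ for all $s\in S$.*

*Proof.* The Hermitian norms on $\mathbb C^d$ form a complete CAT(0) space. In it $\operatorname{dist}(q,gq)^2=\sum_i\log^2\sigma_i$, where the $\sigma_i$ are the singular values of $g$ with respect to $q$. Let $L=\inf_q\max_{s\in S}\operatorname{dist}(q,sq)$.

By John's theorem there is a Hermitian norm $q$ within a factor $\sqrt d$ of $\|\cdot\|_t$. Let $R_j$ be the circumradius of $S^jq$. Then $R_k\le\sqrt d\,(kt+\log d)$.

Let $o$ be the circumcentre of $S^jq$ and let $s\in S$. Both $o$ and $so$ are within $R_j$ of every point of $S^{j-1}q$. The CAT(0) inequality at their midpoint gives
$$R_{j-1}^2\le R_j^2-\tfrac14\operatorname{dist}(o,so)^2 .$$
Hence $kL^2/4\le R_k^2$. Letting $t$ decrease to $r_v$, we get $L\le2\sqrt{d/k}\,(1+\log d)<4d/\sqrt k$. ∎

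**Lemma 3.** *Split the eigenvalues of a $d\times d$ matrix $g$, with multiplicity, into two nonempty lists $(\lambda_i)$ and $(\mu_j)$ with no common value. Let $P$ be the spectral projection associated with the first list, and let $R=\prod_{i,j}(\lambda_i-\mu_j)$. Then $RP$ is an integer polynomial in $g$ and its eigenvalues, of degree at most $2d^2$ and length at most $e^{2d^2}$.*

*Proof.* Let $f_1(t)=\prod(t-\lambda_i)$ and $f_2(t)=\prod(t-\mu_j)$. Their resultant is $R=A_1f_1+A_2f_2$, where the $A_i$ have degree less than $d$ and their coefficients are cofactors of the $d\times d$ Sylvester matrix. Evaluating on the image and on the kernel of $P$ gives $RP=A_2(g)f_2(g)$.

As a polynomial in the eigenvalues, each entry of the Sylvester matrix has degree at most $d$ and length at most $2^d$. So $A_2f_2$ has total degree at most $d^2+d$ and length at most $d!\,2^{d^2}$. ∎

The last lemma is a quantitative case of Bilu's equidistribution theorem [Bi]. We prove it by the usual discriminant argument.

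**Lemma 4.** *Let $0<\eta\le1/2$. Suppose that $\alpha\in K^*$ is not a root of unity and that $h(\alpha)\le\eta^2$. Then*
$$\int_\infty\log\max(|1-\alpha|_v,\eta)\le O(\eta^{1/3}),$$
*and the archimedean places with $|1-\alpha|_v<\eta/3$ have mass $O(\eta^{1/3})$.*

*Proof.* For $|u|=1$ let $\kappa(u)=e^{\eta/2}|1-e^{-\eta}u|$. Then
$$\kappa(u)^2=|1-u|^2+4\sinh^2(\eta/2),\qquad \log\kappa(u)=\frac\eta2-\sum_{k\ge1}\frac{e^{-k\eta}}k\operatorname{Re}u^k .$$
In particular $\kappa(u)\ge\max(|1-u|,\eta)$. For $z,z'\in\mathbb C^*$ write $u=z/|z|$ and $t=|\log|z||$, and define $u',t'$ similarly. Bernoulli's inequality $1+(e^t-1)/\eta\le e^{t/\eta}$ gives
$$\max(|z-z'|,\eta)\le\kappa(u\bar u')+(e^t-1)+(e^{t'}-1)\le\kappa(u\bar u')\,e^{(t+t')/\eta}.\tag{3}$$

Let $\alpha_1,\dots,\alpha_D$ be the conjugates of $\alpha$, with corresponding $u_i$ and $t_i$. Put $c_k=\frac1D\sum_iu_i^k$. We have $\frac1D\sum t_i\le2h(\alpha)$. The leading coefficient $a_0$ of the minimal polynomial over $\mathbb Z$ is at most $e^{Dh(\alpha)}$.

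The discriminant is a nonzero integer, so $a_0^{2D-2}\prod_{i\ne j}|\alpha_i-\alpha_j|\ge1$. Take logarithms, divide by $D^2$, apply (3), and restore the diagonal terms using $\kappa(1)\ge\eta$. This gives
$$\sum_{k\ge1}\frac{e^{-k\eta}}k|c_k|^2\le2h(\alpha)+\frac{4h(\alpha)}\eta+\frac\eta2+\frac{\log(1/\eta)}D .$$
By (1), $D\ge c/\eta$, so the right side is $O(\eta\log(1/\eta))$. By Cauchy–Schwarz,
$$\sum_{k\ge1}\frac{e^{-k\eta}}k|c_k|=O\big(\eta^{1/2}\log(1/\eta)\big)=O(\eta^{1/3}).$$
Applying (3) with $z=\alpha_i$ and $z'=1$, and averaging over $i$, proves the first assertion.

At finite places $|1-\alpha|_v\le\max(1,|\alpha|_v)$. Hence $\int_\infty\log|1-\alpha|_v\ge-h(\alpha)$ by the product formula. So the nonnegative function
$$\log\max(|1-\alpha|_v,\eta)-\log|1-\alpha|_v$$
has archimedean integral $O(\eta^{1/3})$. It exceeds $1$ where $|1-\alpha|_v<\eta/3$, which proves the second assertion. ∎

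## 3. The height gap for simple groups

In §§3–4, $V$ is a simple Lie algebra of dimension $d$ with a Chevalley basis, and $H\subset\mathrm{SL}(V)$ is its group of inner automorphisms. This group is connected, defined over $\mathbb Q$, and absolutely irreducible on $V$.

Call a generating set $S\subset H(K)$ *admissible* if $\Gamma=\langle S\rangle$ is Zariski dense in $H$ and $S$ contains an active element $a$. Thus $a$ has an eigenvalue on $V$ that is not a root of unity, or is unipotent and nontrivial.

Let $U$ be an absolutely irreducible $H$-module of dimension $m$. Then $S^{m^2}$ spans $\operatorname{End}(U)$. Indeed, the spans of the sets $S^k$ increase strictly until they equal the span of $\Gamma$, which is $\operatorname{End}(U)$ by Burnside's theorem.

**Proposition 5.** *If $S$ is admissible, then $\hat h(S)\ge c\,d^{-144}$.*

*Proof.* Let $\eta=c_0d^{-16}$, with $c_0$ a sufficiently small absolute constant. Suppose that $\hat h(S)\le\eta^9$.

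**Step 1: almost unitary places.** The archimedean places with $r_v>\eta^8$ have mass at most $\eta$. At any other archimedean place, Lemma 2 gives a Hermitian norm with
$$\log\|s\|\le\sigma=O(d\eta^4)\qquad(s\in S).$$
By polar decomposition, every element of $S^{d^2}$ is then within $O(d^3\eta^4)$ of a unitary matrix.

Triangularize $a$ in an orthonormal basis. Write $a=\Delta+N$, with $\Delta$ diagonal and $N$ strictly upper triangular. The singular values of $a$ and the moduli of its eigenvalues lie in $[e^{-\sigma},e^\sigma]$. Comparing Hilbert–Schmidt norms gives $\|N\|^2\le d(e^{2\sigma}-e^{-2\sigma})$. Therefore
$$\|N\|=O(d\eta^2).\tag{4}$$

**Step 2: the unipotent case.** Suppose that $a$ is unipotent, so that $\Delta=1$. Let $w\in S^{d^2}$, and suppose that $(a-1)w$ has an eigenvalue $z\neq0$. By (4), $|z|_v\le1/2$ on a set of archimedean places of mass at least $1-\eta$. Applying Lemma 1 at all other places, we get
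$$0=\int\log|z|_v\le(d^2+1)\eta^9+\eta\log2-(1-\eta)\log2<0 .$$
Thus $(a-1)w$ is nilpotent, and so has trace zero, for every $w\in S^{d^2}$. These elements $w$ span $\operatorname{End}(V)$, so $a=1$. This is a contradiction.

**Step 3: a projection.** Now suppose that $a$ has an eigenvalue that is not a root of unity. Let $(\lambda_i)$ list all such eigenvalues, and let $(\mu_j)$ list the others. The second list contains $1$, since the semisimple part of $a$ lies in a maximal torus. Define $P$ and $R$ as in Lemma 3. Then $P\ne0,1$.

Call an archimedean place *good* if $r_v\le\eta^8$ and $|\lambda_i-\mu_j|_v\ge\eta/3$ for all $i,j$. Each $\alpha=\lambda_i/\mu_j$ is not a root of unity and has height at most $\hat h(S)$. Moreover $|1-\alpha|_v=|\lambda_i-\mu_j|_v$. By Lemma 4, the archimedean places that are not good have mass
$$\beta=O(d^2\eta^{1/3}).$$
The integrand in Lemma 4 is at least $\log\eta$. Discarding the places that are not good therefore gives
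$$\int_{\rm good}\log|R|_v\le d^2\big(O(\eta^{1/3})+\beta\log(1/\eta)\big)=O(d^4\eta^{1/4}).\tag{5}$$

Fix a good place. Let $P_0$ be the spectral projection of $\Delta$ associated with $(\lambda_i)$. It is an orthogonal projection. Compute $P$ and $P_0$ by integrating resolvents along the boundary of the union of the discs of radius $\eta/6$ centred at the $\lambda_i$.

This contour has length $O(d\eta)$ and is at distance at least $\eta/6$ from every eigenvalue. On it $\|(\zeta-\Delta)^{-1}\|\le6/\eta$, and hence $\|(\zeta-a)^{-1}\|\le12/\eta$ by (4). The two resolvents thus differ by $O(\|N\|/\eta^2)$, so
$$\|P-P_0\|=O(d^2\eta).$$

Write $[X,Y]=XY-YX$. Any two orthogonal projections satisfy
$$\|[P_0,Q_0]\|=\tfrac14\|[2P_0-1,\,2Q_0-1]\|\le\tfrac12 .$$
With Step 1, this shows that at every good place
$$\|[P,uPu^{-1}]\,w\|\le\tfrac23\qquad(u,w\in S^{d^2}).\tag{6}$$

**Step 4: the product formula.** For $u,w\in S^{d^2}$ put $Z=R^2[P,uPu^{-1}]\,w$. By Lemma 3, Lemma 1 applies to $Z$ with $k=7d^2$ and $\ell=e^{5d^2}$.

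Suppose that $Z$ has an eigenvalue $z\ne0$. Use (5) and (6) at good places and Lemma 1 elsewhere:
$$0=\int\log|z|_v\le7d^2\eta^9+5d^2\beta+O(d^4\eta^{1/4})+(1-\beta)\log\tfrac23 .$$
The right side is negative when $c_0$ is small. So $Z$ is nilpotent and has trace zero. Letting $w$ vary, we obtain $[P,uPu^{-1}]=0$ for all $u\in S^{d^2}$.

The spans of the sets $\{uPu^{-1}:u\in S^k\}$ stabilize by $k=d^2$. Hence $P$ commutes with all its $\Gamma$-conjugates, and so these conjugates commute with each other. Commuting idempotents are simultaneously diagonalizable, so there are only finitely many of them.

A subgroup of finite index in $\Gamma$ therefore commutes with $P$. It is Zariski dense in $H$, because $H$ is connected. This contradicts the irreducibility of $V$. ∎

## 4. From height to non-amenability

For a generating set $S$ of a group $\Gamma$, put
$$\delta(S)=\inf_\nu\max_{s\in S}\|s\nu-\nu\|_1,$$
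where $\nu$ ranges over probability measures on $\Gamma$. Taking $\nu$ uniform on a finite set $A$ shows that
$$|SA|\ge(1+\delta(S)/2)|A|.\tag{7}$$
If $\phi$ is a homomorphism defined on a subgroup $\Lambda<\Gamma$, and $T\subset\phi(\Lambda\cap S^k)$ generates $\phi(\Lambda)$, then
$$\delta(T)\le k\,\delta(S).\tag{8}$$
To see this, push $\nu$ forward by a $\Lambda$-equivariant map $\Gamma\to\Lambda$, obtained from coset representatives, and then by $\phi$.

**Proposition 6.** *If $S$ is admissible, then $\delta(S)\ge d^{-O(1)}$.*

*Proof.* By Proposition 5 and (8), we may replace $S$ by $S^k$ with $k=d^{O(1)}$ and assume that $\hat h(S)\ge1$.

Let $x_0\in V$ be a highest weight vector, of weight $\theta$. Let $W\subset V\otimes V$ be the irreducible submodule generated by $x_0\otimes x_0$. It consists of symmetric tensors, and it contains $x\otimes x$ for every $x$ in the orbit $Y=\Gamma x_0$.

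Every weight of $V\otimes V$ is a weight of $W$. Indeed, all its Weyl conjugates are at most $2\theta$ in the dominance order, and this property characterizes the weights of $W$ [Hu, §21.3].

**Step 1: choosing a place.** For $U\in\{V,W\}$, of dimension $m\le d^2$, choose elements $w_1^U,\dots,w_{m^2}^U$ of $S^{m^2}$ that form a basis of $\operatorname{End}(U)$. Then
$$\tau_U=\det\big(\operatorname{tr}_U(w_i^Uw_j^U)\big)_{i,j}\ne0 .$$
Each entry has absolute value at most $m^{e_v}e^{4m^2r_v}$. Hence $h(1/\tau_U)=h(\tau_U)\le d^{O(1)}\hat h(S)$. The nonnegative function
$$f_v=e_v\log d+\log^+|1/\tau_V|_v+\log^+|1/\tau_W|_v$$
therefore satisfies $\int f_v\le d^{O(1)}\int r_v$. So there is a place $v$ with
$$r:=r_v>0,\qquad f_v\le d^{O(1)}r .$$
From now on we work over $\mathbb C_v$.

Call a number or an operator *controlled* if its absolute value or norm is at most $\exp(d^{O(1)}r)$. Thus $1/\tau_V$ and $1/\tau_W$ are controlled. A product of $d^{O(1)}$ controlled factors is controlled. So is a sum of $\exp(d^{O(1)})$ controlled terms: at a finite place this is the ultrametric inequality, and at an archimedean place it follows from $1/r\le d^{O(1)}$. We apply these rules a bounded number of times, so all exponents remain absolute.

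The norm $\|\cdot\|_{3r/2}$ is close to the sup norm in a suitable basis of $V$. The distortion is at most $d$ if $v$ is archimedean, and can be made arbitrarily close to $1$ if $v$ is finite. Use this sup norm on $V$, the corresponding sup norm on $V\otimes V$, and its restriction to $W$. Then $\|x\otimes y\|=\|x\|\|y\|$, and words of length $d^{O(1)}$ are controlled on both $V$ and $W$.

By Cramer's rule, every $A\in\operatorname{End}(U)$ can be written as
$$A=\sum_ic_iw_i^U,\qquad |c_i|\le\exp(d^{O(1)}r)\max_j|\operatorname{tr}_U(Aw_j^U)|.\tag{9}$$

**Step 2: a gap between eigenvalues.** By (2), for each $k$ there is $w\in S^k$ with $\|w\|\ge e^{kr}$. By (9) for $U=V$, some $ww_j^V$ has an eigenvalue of modulus at least $\exp((k-d^{O(1)})r)$. So some word $g$ of length $d^{O(1)}$ has an eigenvalue of modulus at least $e^{dr}$.

Since $\det g=1$, it also has an eigenvalue of modulus at most $1$. Hence it has eigenvalues $\lambda,\mu$ with $|\lambda|\ge e^r|\mu|$ and with no eigenvalue modulus strictly between $|\mu|$ and $|\lambda|$. Let $P$ be the spectral projection for the eigenvalues of modulus at least $|\lambda|$, and let $Q=1-P$.

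The eigenvalues of $g$ and their inverses are controlled. Two eigenvalues on opposite sides of the gap differ by at least $|\lambda|$ if $v$ is finite, and by at least $(1-e^{-r})|\lambda|$ otherwise. The inverses of these differences are therefore controlled. By Lemma 3, so are $P$ and $Q$.

For an operator $T$ with eigenvalues $\mu_1,\dots,\mu_q$, Newton interpolation and Cayley–Hamilton give
$$T^j=\sum_{i=0}^{q-1}h_{j-i}(\mu_1,\dots,\mu_{i+1})\prod_{l=1}^{i}(T-\mu_l).$$
Here $h_k$ is the complete homogeneous symmetric polynomial of degree $k$, and is zero for $k<0$. For $q\le d$, each one occurring has at most $(j+1)^d$ monomials. This count matters only if $v$ is archimedean, and then we use
$$(j+1)^d\le d!\,(4/r)^de^{r/4}\cdot e^{jr/4},$$
in which the factor before $e^{jr/4}$ is controlled.

Apply the formula to $g$ on $QV$ and to $g^{-1}$ on $PV$. We obtain $B=d^{O(1)}$ such that, for all $x\in V$ and $j\ge0$,
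$$\|Qg^jx\|\le e^{(B+j/4)r}|\mu|^j\|Qx\|,\qquad \|Pg^jx\|\ge e^{-(B+j/4)r}|\lambda|^j\|Px\|.$$
When $Px$ and $Qx$ are both nonzero, put $F(x)=r^{-1}\log(\|Px\|/\|Qx\|)$. Then
$$F(g^jx)\ge F(x)+j/2-2B.\tag{10}$$

**Step 3: a covering of $Y$.** We claim that for some $B'=d^{O(1)}$ the set
$$E=\{x\in Y:\ Px\ne0,\ Qx\ne0,\ |F(x)|\le B'\}$$
satisfies
$$Y=\bigcup_i\,(w_i^W)^{-1}E.\tag{11}$$

The semisimple part of $g$ lies in a maximal torus, and every weight of $V\otimes V$ occurs in $W$. So $g$ has an eigenvector $z\in W$ with eigenvalue $\lambda\mu$ and norm $1$. Since $|\mu|^2<|\lambda\mu|<|\lambda|^2$, both $P\otimes P$ and $Q\otimes Q$ annihilate $z$. Thus
$$z=(P\otimes Q)z+(Q\otimes P)z .$$
The two terms have equal norms, because $z$ is symmetric. Hence $\|(P\otimes Q)z\|\ge2^{-e_v}$.

Take $x\in Y$ and rescale it to have norm $1$, which does not affect $F$. Some coordinate of $x\otimes x\in W$ has absolute value $1$. So there is $A\in\operatorname{End}(W)$, of rank one and norm $1$, with $A(x\otimes x)=z$. By (9),
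$$(P\otimes Q)z=\sum_ic_i\,(Pw_i^Wx)\otimes(Qw_i^Wx)$$
with controlled coefficients $c_i$. For some $i$, therefore,
$$\|Pw_i^Wx\|\,\|Qw_i^Wx\|\ge\exp(-d^{O(1)}r).$$
Both factors are controlled, so $|F(w_i^Wx)|\le d^{O(1)}$. This proves (11).

**Step 4: conclusion.** Choose an integer $J=d^{O(1)}$ larger than $4B+4B'$, and put $b=g^J$. By (10), the sets $b^jE$ with $j\ge0$ are pairwise disjoint. Let the integer $M=d^{O(1)}$ bound the number of elements $w_i^W$, their word lengths, and the word length of $b$.

Let $\delta>\delta(S)$. Pushing forward by the orbit map gives a probability measure $\nu$ on $Y$ with $\|s\nu-\nu\|_1\le\delta$ for all $s\in S$. By (11), $\nu(E)\ge1/M-M\delta$. Consequently
$$1\ge\sum_{j=0}^{2M-1}\nu(b^jE)\ge2M\Big(\frac1M-M\delta-2M^2\delta\Big)\ge2-6M^3\delta .$$
Hence $\delta(S)\ge1/(6M^3)$. ∎

## 5. Proof of Theorem D

**Reduction to a simple group.** Let $a\in S$ be active. The group $\Gamma$ permutes the simple ideals of $\mathfrak s$. Some positive power of $a$ preserves all of them. On one of them, say $V$, this power has an eigenvalue that is not a root of unity, or is unipotent and nontrivial, according to the type of $a$. Note that $\dim V\le d^2$. Let $H$ be the group of inner automorphisms of $V$.

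Let $\Gamma_1$ consist of the elements of $\Gamma$ that preserve $V$ and act on it by inner automorphisms. A simple Lie algebra has at most $6$ outer automorphism classes, so $m=[\Gamma:\Gamma_1]\le6d^2$.

By Schreier's lemma, $\Gamma_1\cap S^{2m}$ generates $\Gamma_1$. This set contains $a^j$ for some $1\le j\le m$. Let $T\subset H$ be its image. The Zariski closure of $\Gamma_1$ contains $G^\circ$, so $\langle T\rangle$ is Zariski dense in $H$. The image $a'$ of $a^j$ is active.

**Part 1.** If the entries of $S$ are algebraic, all these objects are defined over a number field, and $T$ is admissible. As a $\Gamma_1$-module, $V$ is a subquotient of the space of $d\times d$ matrices under conjugation. Since $S$ is symmetric, $r_v(T)\le4m\,r_v(S)$ at every place. Part 1 now follows from Proposition 5.

**Part 2.** We specialize $T$ to algebraic numbers. Let $\mathcal A\subset\mathbb C$ be the $\overline{\mathbb Q}$-algebra generated by the following finitely many numbers:

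* the entries of $T$ in a Chevalley basis;
* the inverse of a determinant witnessing that $\langle T\rangle$ spans $\operatorname{End}(V)$;
* an eigenvalue $\lambda$ of $a'$ that is not a root of unity or, in the unipotent case, the inverse of a nonzero entry of $a'-1$.

By the Nullstellensatz there is a $\overline{\mathbb Q}$-algebra homomorphism $\phi:\mathcal A\to\overline{\mathbb Q}$. If $\lambda$ is algebraic, $\phi$ fixes it. If $\lambda$ is transcendental, Chevalley's constructibility theorem shows that $\phi(\lambda)$ can take all but finitely many values, and we choose it to be an integer greater than $1$.

In every case $\phi(a')$ has an eigenvalue that is not a root of unity, or is unipotent and nontrivial. So $\phi(T)$ generates an infinite subgroup of $H(\overline{\mathbb Q})$ that is irreducible on $V$. The Lie algebra of its Zariski closure is a nonzero invariant subspace of $\operatorname{Lie}(H)\cong V$, and hence is all of $V$. Thus $\phi(T)$ is admissible.

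By (8) and Proposition 6,
$$\delta(S)\ge\frac{\delta(\phi(T))}{2m}\ge d^{-O(1)} .$$
Part 2 follows from (7). ∎

## 6. The Margulis lemmas

Let $\Gamma<\mathrm{GL}_d(\mathbb R)$ be discrete, and fix a Euclidean norm. The set
$$S=\{\gamma\in\Gamma:\ \|\gamma\|,\|\gamma^{-1}\|\le e^\varepsilon\}$$
is finite. By discreteness there is $\rho>0$ with $\|\gamma-1\|\ge\rho$ for all $\gamma\ne1$ in $\Gamma$. The elements of $S^k$ have norm at most $e^{k\varepsilon}$ and are $\rho e^{-k\varepsilon}$-separated. Comparing volumes in $\mathbb R^{d^2}$ gives
$$\lim_{k\to\infty}|S^k|^{1/k}\le e^{2d^2\varepsilon}.\tag{12}$$

**Proof of Theorem A.** View $\Gamma$ as a subgroup of $\mathrm O(n,1)$. For the Euclidean norm on $\mathbb R^{n+1}$ determined by $x$, we have $\|\gamma^{\pm1}\|=e^{\operatorname{dist}(x,\gamma x)}$. So the set $S$ above generates $\Lambda=\Gamma_\varepsilon(x)$. Let $a\in S$ be loxodromic, or unipotent and nontrivial.

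Suppose that $\Lambda$ is not elementary. Let $U\subset\mathbb R^{n,1}$ be the span of the null lines in its limit set. This is an invariant Lorentzian subspace, and $U^\perp$ is positive definite. Hence $a|_U$ has an eigenvalue greater than $1$, or is unipotent and nontrivial. Let $G$ be the Zariski closure of $\Lambda|_U$.

We check that $G^\circ$ is irreducible on $U_{\mathbb C}$. The subgroup $\Lambda_0$ of elements restricting into $G^\circ$ has finite index in $\Lambda$. So it has the same limit set and acts minimally on it, and the repelling points of its loxodromic elements are dense there.

Let $y\ne0$ lie in a $G^\circ$-invariant subspace. The repelling points span $U$, so $y$ is not orthogonal to the repelling point of some loxodromic $g\in\Lambda_0$. The lines $g^k\mathbb Cy$ converge to the attracting point of $g$. The subspace therefore contains a limit point. By minimality it contains the whole limit set, and so equals $U_{\mathbb C}$.

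It follows that the radical of $G^\circ$ consists of scalars. The only orthogonal scalars are $\pm1$, so $G^\circ$ is semisimple. By case (a) of §1, $a|_U$ is active. Theorem D, applied to $S|_U$, and (12) now give
$$1+(n+1)^{-O(1)}\le e^{2(n+1)^2\varepsilon}.$$
This is false when $\varepsilon\le n^{-C}$ and $C$ is large. ∎

**Proof of Corollary B.** The noncompact case is Gendulphe's theorem quoted in §1. Let $M=\Gamma\backslash\mathbb H^n$ be closed, so that every nontrivial element of $\Gamma$ is loxodromic. Let $\varepsilon=n^{-C}$ be as in Theorem A.

Suppose that every $x\in\mathbb H^n$ is moved less than $\varepsilon$ by some nontrivial element. By Theorem A, all such elements at $x$ have the same axis. This axis is a locally constant function of $x$, and hence is constant. It is then $\Gamma$-invariant, which is impossible for a cocompact group.

So $M$ contains an embedded ball of radius $\varepsilon/2$. The volume of this ball is at least that of a Euclidean ball of the same radius, which is at least $(\varepsilon/\sqrt n)^n$. Enlarging $C$ gives all the assertions. ∎

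**Proof of Theorem C.** Let $\Lambda=\langle S\rangle$, with Zariski closure $G$. By case (b) of §1, Theorem D and (12), $\Lambda$ is virtually solvable when $C$ is large. In a neat group every cyclic subgroup has connected Zariski closure. So $G$ is connected, and hence solvable.

The group $[\Lambda,\Lambda]$ is discrete, and Zariski dense in the unipotent group $[G,G]$. Let $\mathfrak n$ be the real Lie algebra of $[G,G]$. By Malcev's theory [Ra, Theorems 2.1 and 2.12], a discrete Zariski-dense subgroup of a real unipotent group is a lattice, and its logarithms generate a lattice in the Lie algebra. Thus $\operatorname{Ad}(\Lambda)$ preserves a lattice in $\mathfrak n$.

For $s\in S$, the eigenvalues of $\operatorname{Ad}(s)$ on $\mathfrak n$ are therefore algebraic integers of degree at most $d^2$. All their conjugates have modulus at most $e^{2\varepsilon}$, so their heights are at most $2\varepsilon$. For large $C$ they are roots of unity by (1). By neatness they equal $1$.

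By the Lie–Kolchin theorem, $G$ acts on $\mathfrak n_{\mathbb C}$ by triangular matrices. The diagonal characters are trivial on $S$, and hence on $G$. So $\operatorname{Lie}(G)$ acts nilpotently on its derived algebra. Therefore $G$ is nilpotent, and so is $\Lambda$. ∎
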